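\documentclass[11pt, leqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Ee}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\title[The hyperbolic circle problem]{The hyperbolic circle problem with one special point}
\author{Claude}
\date{Autonomous unpublished manuscript}

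\begin{document}

\begin{abstract}
We improve Selberg's error term $O(X^{2/3})$ in the hyperbolic circle problem, for the modular group and the other groups attached to Eichler orders, when the center is a CM point and the orbit is arbitrary, excluding only CM by the same field. If the center is replaced by a closed geodesic, we save a power of the logarithm for every orbit.
\end{abstract}

\maketitle

\section{Introduction}

We study the number of points of an orbit of a Fuchsian group $\Gamma$ in a large hyperbolic circle,
\begin{equation}\label{Ndef}
 N(w,z;X)=\#\{\gamma\in\Gamma\,:\,2\cosh\rho(\gamma z,w)\le X\},
\end{equation}
where $\rho$ is the distance in the upper half plane $\Hh$. If $r(n)$ counts the representations of $n$ as a sum of two squares, the additive problem $\sum_{n\le x}r(n)r(n+m)$ reduces to counts of this kind \cite[\S12]{iwaniec}. The work of Chamizo \cite{chamizo} and of Assing and Humphries \cite{AH} concerns its uniformity in $m$. For fixed $m$ their error term $O(x^{2/3})$ is inherited from a theorem of Selberg \cite{selberg}, which gives the error $O(X^{2/3})$ in \eqref{Ndef}.

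The expected exponent is $1/2+\epsilon$. This is now known for almost every $z$ \cite{CD}, but the proof does not apply to any given point. The only improvement for prescribed points that we have found in the literature is due to Chatzakos, Cherubini, Lester and Risager \cite{CCLR}. They save $(\log X)^{1/6}$ when $\Gamma$ is the modular group and $z$, $w$ are Heegner points of different squarefree discriminants. Their proof needs an $L$-function attached to each of the two points. Here we show that one of the points can be arbitrary.
\medskip

Let $B\subset M_2(\R)$ be an indefinite quaternion algebra over $\Q$, let $\OO$ be an Eichler order in $B$ and let $\OO(n)$ be the set of its elements of determinant $n$. Throughout the paper
\[
 \Gamma=\OO(1)/\{\pm1\}.
\]
This covers $\mathrm{PSL}_2(\Z)$, the groups $\Gamma_0(N)/\{\pm1\}$ and the cocompact groups of Shimura curves. A \emph{CM point} is the fixed point in $\Hh$ of an imaginary quadratic field $K\subset B$. A \emph{closed geodesic} is the axis of a hyperbolic element of $\Gamma$, which generates a real quadratic field $K\subset B$. We denote any of these objects by $\fs$, and we call $K$ its field and $\fo=K\cap\OO$ its order.

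Let $\Gamma_\fs$ be the trivial group if $\fs$ is a point and the centralizer of $K$ in $\Gamma$ if $\fs$ is a geodesic. We put
\[
 E(\fs,z;X)=\#\{\gamma\in\Gamma_\fs\backslash\Gamma\,:\,2\cosh\rho(\gamma z,\fs)\le X\}
 -\frac{c_\fs X}{\vol(\Gamma\backslash\Hh)},
\]
where $c_\fs$ is $\pi$ for a point and the length of $\Gamma_\fs\backslash\fs$ for a geodesic. The second case is Huber's problem of counting in a conjugacy class \cite{huber}. The bound $O(X^{2/3})$ for it is due to Good \cite{good} (see also \cite{CP}).

Our rate of decay depends on how far $z$ is from the CM points. To measure it, let $L(z,\varepsilon)$ be the least $n\ge1$ such that $\rho(\alpha z,z)\le\varepsilon$ for some non-scalar $\alpha\in\OO(n)$. If $z$ is not a CM point then $L(z,\varepsilon)\to\infty$ as $\varepsilon\to0$, because for each $n$ only finitely many elements of $\OO(n)$ move $z$ by less than~$1$.

\begin{theorem}\label{main}
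Let $\fs$ be a CM point or a closed geodesic and let $z\in\Hh$. If both are CM points, assume that their fields are not isomorphic. Then
\[
 E(\fs,z;X)=o\big(X^{2/3}\big).
\]
More precisely, with $L=\min\big(X,L(z,X^{-1/4})\big)$,
\[
 E(\fs,z;X)\ll
 \begin{cases}
  X^{2/3}(\log X)^{-1/6}&\text{if $z$ is a CM point},\\
  X^{2/3}(\log 3L)^{-1/12}&\text{otherwise}.
 \end{cases}
\]
The exponent $1/12$ can be replaced by $1/6$ if the narrow class group of $\fo$ has exponent at most $2$.
\end{theorem}

For geodesics the dependence on $L$ can be removed at the cost of a smaller exponent.

\begin{theorem}\label{geod}
If $\fs$ is a closed geodesic then, for every $z\in\Hh$,
\[
 E(\fs,z;X)\ll X^{2/3}(\log X)^{-1/36}.
\]
\end{theorem}

Let $J_z\in\mathrm{SL}_2(\R)$ be a matrix of trace zero fixing $z$. We say that a non-CM point $z$ is \emph{Liouville} if for every $A$ there is a nonzero $\xi\in\OO$ of trace zero with $\dist(\xi,\R J_z)\le(2+\|\xi\|)^{-A}$. These points form a set of Hausdorff dimension zero. For $B=M_2(\Q)$, a point is not Liouville if $\Re z$ or $|z|^2$ is an irrational non-Liouville number. In particular no algebraic point is Liouville.

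\begin{corollary}\label{dioph}
If $z$ is not Liouville then $\log 3L$ can be replaced by $\log X$ in Theorem~\ref{main}.
\end{corollary}

Taking the modular group, $\fs=i$ and $z=iy$, we get the following example.

\begin{corollary}\label{example}
For every irrational $y>0$, the number of integer solutions of
\[
 ad-bc=1,\qquad y(a^2+c^2)+y^{-1}(b^2+d^2)\le X
\]
is $6X+o(X^{2/3})$. The error is $O\big(X^{2/3}(\log X)^{-1/6}\big)$ if $y$ is algebraic.
\end{corollary}

The additive problem concerns, in essence, the average of $r$ over a reducible quadratic polynomial. We obtain a saving for irreducible ones (we set $r(n)=0$ for $n<0$).

\begin{corollary}\label{quad}
If $k\in\Z$ and $|k|$ is not a square, there is a constant $C_k$ such that
\[
 \sum_{1\le n\le x}r(n^2+k)=C_kx+O\big(x^{2/3}(\log x)^{-1/6}\big).
\]
\end{corollary}

Two limitations should be stated at once. We do not lower the exponent $2/3$. Also, the case $z=w$ is excluded, so we do not improve the error term for $\sum r(n)r(n+m)$ itself. We discuss both in the last section.

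\section{Preliminary results}\label{prelim}

In this section we reduce the problem to bounding an inner product between small neighborhoods of $\fs$ and $z$, and we compute how the Hecke operators act on these neighborhoods. Implied constants may depend on $\OO$, $\fs$ and $z$. We write $\mu$ for the hyperbolic area and $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\Gamma\backslash\Hh)$.
\medskip

Let $q$ be the product of the discriminants of $\OO$, of $\fo$ and, when $z$ is a CM point, of the order of $z$. For $(n,q)=1$ the Hecke operators
\[
 T_nf(v)=\frac1{\sqrt n}\sum_{\alpha\in\OO(1)\backslash\OO(n)}f(\alpha v)
\]
are bounded and self-adjoint. They commute with each other and with the bounded functions of the Laplacian, and they satisfy
\begin{equation}\label{hecke}
 T_mT_n=\sum_{k\mid(m,n)}T_{mn/k^2}.
\end{equation}
We parametrize the spectrum of the Laplacian as $1/4+t^2$. By the theorem of Kim and Sarnak \cite[App.\,2]{kim}, and the Jacquet--Langlands correspondence in the cocompact case, $|\Im t|\le7/64$ except for the constant eigenfunction.

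Let $d\in\{0,1\}$ be the dimension of $\fs$. Define
\[
 F_{\fs,r}(v)=\#\{\gamma\in\Gamma_\fs\backslash\Gamma\,:\,\rho(\gamma v,\fs)\le r\},
\]
and define $F_{z,r}$ in the same way for any point $z$. These functions are bounded and have compact support modulo $\Gamma$. For $\delta\le1$ they are bounded uniformly in $\delta$, hence
\begin{equation}\label{trivial}
 \|F_{\fs,\delta}\|^2\ll\delta^{2-d}\qquad\text{and}\qquad\|F_{z,\delta}\|^2\ll\delta^2.
\end{equation}

Put $m_0(x)=2\pi\sinh x$ and $m_1(x)=2\cosh x$. Let $\phi_t$ be the regular solution of
\[
 (m_d\phi')'+(\tfrac14+t^2)m_d\phi=0,\qquad\phi(0)=1,\quad\phi'(0)=0,
\]
and let $h^d_r(t)=\int_0^r\phi_t(x)m_d(x)\,dx$. If $u$ is a $\Gamma$-invariant eigenfunction with parameter $t$, then unfolding and separating variables in polar or Fermi coordinates gives
\begin{equation}\label{unfold}
 \int_{\Gamma\backslash\Hh}F_{\fs,r}\,u\;d\mu=h^d_r(t)\,u(\fs).
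\end{equation}
For $d=1$, $u(\fs)$ means the integral of $u$ over $\Gamma_\fs\backslash\fs$.

\begin{lemma}\label{transf}
Let $R\ge1$ and $0<\delta,\Delta\le1$, and let $1/4+t^2>0$.
\begin{enumerate}
 \item[(i)] If $(1/4+t^2)\delta^2\le1$ then $h^d_\delta(t)\gg\delta^{2-d}$.
 \item[(ii)] If $t\ge1$ then $h^d_R(t)\ll e^{R/2}t^{(d-3)/2}$.
 \item[(iii)] If $|t|\le1$ and $|\Im t|\le7/64$ then $h^d_R(t)\ll e^{5R/8}$.
 \item[(iv)] $h^0_\Delta(t)\ll\Delta^2\min\big(1,(\Delta|t|)^{-3/2}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\lambda=1/4+t^2$. The quantity $\lambda\phi_t^2+\phi_t'^2$ does not increase, so $|\phi_t|\le1$. As $m_d$ increases, the equation gives $|\phi_t'(x)|\le\lambda x$. Thus $\phi_t\ge1/2$ on $[0,\delta]$, which proves (i).

For $d=0$ the other bounds are classical \cite[Lemma 2.4]{chamizo_ls}. They come from
\[
 h^0_r(t)=4\sqrt2\int_0^r(\cosh r-\cosh x)^{1/2}\cos(tx)\,dx.
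\]
For $d=1$, the function $y(x)=\phi_t(x)\sqrt{\cosh x}$ satisfies $y''+t^2y=y/(4\cosh^2x)$, that is,
\[
 y(r)=\cos(tr)+\int_0^r\frac{\sin t(r-x)}{4t\cosh^2x}\,y(x)\,dx.
\]
If $t\ge1$, Gronwall's inequality gives $y\ll1$ and then $y'\ll t$. Now (ii) follows from $h^1_R(t)=-2\lambda^{-1}\phi_t'(R)\cosh R$. In case (iii) the same inequality gives $y(r)\ll e^{r/8}$, and it remains to integrate.
\end{proof}

By \eqref{trivial} the hypothesis of the next result holds with $\omega=1$, and this recovers the bounds of Selberg and Good.

\begin{proposition}\label{reduc}
Let $X$ be large and $0<\omega\le1$. Suppose that
\begin{equation}\label{goal}
 \big|\langle UF_{\fs,\delta},F_{z,\delta}\rangle\big|\ll\omega\,\|U\|\,\delta^{2-d/2}
\end{equation}
for every $0<\delta\le\frac14X^{-1/4}$ and every bounded operator $U$ commuting with the Hecke operators. Then
\[
 E(\fs,z;X)\ll(\omega X)^{2/3}+X^{5/8}.
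\]
\end{proposition}

\begin{proof}
Write $X=2\cosh R$ and $\Delta=\omega^{2/3}X^{-1/3}$, and let $A\asymp\Delta^2$ be the area of a disc of radius $\Delta$. The number to be counted is $F_{\fs,R}(z)$. By the triangle inequality it lies between the two quantities $A^{-1}\langle F_{\fs,R\pm\Delta},F_{z,\Delta}\rangle$. We expand them by Parseval's formula, including the Eisenstein series if there are cusps. The constant eigenfunction contributes the main term with an error $O(\Delta X+1)$.

For $T=1,2,4,\dots$ take $\delta=1/(4T)$. By \eqref{unfold}, the range $T\le t<2T$ contributes $\langle UF_{\fs,\delta},F_{z,\delta}\rangle$. Here $U$ is the function of the Laplacian that equals
\[
 \frac{h^d_{R\pm\Delta}(t)\,h^0_\Delta(t)}{A\,h^d_\delta(t)\,h^0_\delta(t)}
\]
in this range and vanishes elsewhere. Lemma~\ref{transf} gives
\[
 \|U\|\,\delta^{2-d/2}\ll X^{1/2}T^{1/2}\min\big(1,(\Delta T)^{-3/2}\big).
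\]
Using \eqref{trivial}, the values $T<X^{1/4}$ contribute $O(X^{5/8})$. The same argument with $\delta=1/4$ and Lemma~\ref{transf}\,(iii) gives $O(X^{5/8})$ for the nonconstant spectrum with $|t|<1$. By \eqref{goal}, the values $T\ge X^{1/4}$ contribute $O(\omega X^{1/2}\Delta^{-1/2})$. Both this and $\Delta X$ are $O\big((\omega X)^{2/3}\big)$.
\end{proof}
\medskip

We turn to the Hecke operators. Let $\PP$ be a set of primes not dividing $q$, and let $b$ be a real multiplicative function with $|b(n)|\le\tau(n)$. For a given $\delta$, we say that $F\in L^2(\Gamma\backslash\Hh)$ has \emph{type $b$ and mass $M$, on $\PP$ and up to $N$}, if
\begin{equation}\label{type}
 \langle T_nF,F\rangle=M\Big(\frac{b(n)}{\sqrt n}+O(n^2\delta)\Big)
\end{equation}
for every $n\le N$ composed of primes of $\PP$. When $\PP$ is not mentioned it consists of all primes not dividing $q$. Let $b_0$ be the characteristic function of the squares.

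\begin{lemma}\label{generic}
If $N<L(z,2\delta)$ then $F_{z,\delta}$ has type $b_0$ and mass $\asymp\delta^2$ up to $N$.
\end{lemma}

\begin{proof}
If $D$ is the disc with center $z$ and radius $\delta$, unfolding gives
\begin{equation}\label{overlap}
 \langle T_nF_{z,\delta},F_{z,\delta}\rangle=\frac1{\sqrt n}\sum_{\alpha\in\OO(n)/\{\pm1\}}\mu(D\cap\alpha^{-1}D).
\end{equation}
For $n\le N$ only the scalars contribute.
\end{proof}

Let $G$ be the narrow class group of $\fo$, that is, the invertible ideals modulo those having a generator of positive norm. For a character $\psi$ of $G$ and $(n,q)=1$ put
\[
 \lambda_\psi(n)=\sum_{\fc\subset\fo,\ \mathrm N\fc=n}\psi(\fc).
\]
This function is multiplicative and bounded by $\tau(n)$. It is real because conjugate ideals lie in inverse classes.

\begin{lemma}\label{special}
Let $\fs$ be a CM point or a closed geodesic and let $\delta$ be small. Then $F_{\fs,\delta}$ is a sum of at most $2|G|$ functions, each of which has type $\lambda_\psi$ for some $\psi$, and mass $\asymp\delta^{2-d}$, up to $1/\delta$.
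\end{lemma}

\begin{proof}
If $d=0$ let $\Omega$ be the disc of radius $\delta$ about $\fs$. If $d=1$ let $\Omega$ be either of the two halves into which $\fs$ cuts its $\delta$-neighborhood. The elements of $K$ of positive norm preserve $\Omega$. Let $\fo^1$ be the group of units of norm $1$ in $\fo$. Choose a fundamental domain $\FF$ for its action on $\Omega$, contained in a compact set independent of $\delta$. Then $\mu(\FF)\asymp\delta^{2-d}$.

Take representatives $\fa$ of the classes of $G$, including $\fo$ itself. Each $\fa$ is locally principal, hence so is the right ideal $\fa\OO$. By Eichler's theorem \cite[Ch.\,28]{voight}, a locally principal right ideal of $\OO$ has a generator of positive determinant. Write $\fa\OO=\beta_\fa\OO$ with $\beta_\fo=1$. At each prime, $\beta_\fa$ is a generator of $\fa$ multiplied on the right by a unit of the completion of $\OO$. Therefore
\begin{equation}\label{ideals}
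 \det\beta_\fa=\mathrm N\fa\qquad\text{and}\qquad K\cap\beta_\fb\OO\beta_\fa^{-1}=\fb\fa^{-1}.
\end{equation}
In particular $\beta_\fa^{-1}\fo\beta_\fa\subset\OO$, and we can define
\[
 F_\fa(v)=\#\{\eta\in\fo^1\backslash\beta_\fa\OO(1)\,:\,\eta v\in\Omega\}.
\]
Unfolding, we get
\begin{equation}\label{overlap2}
 \langle T_nF_\fb,F_\fa\rangle=\frac1{\sqrt n}\sum_{\eta\in\fo^1\backslash\beta_\fb\OO(n)\beta_\fa^{-1}}\mu(\FF\cap\eta^{-1}\Omega).
\end{equation}
Each $\eta\in K$ in this sum contributes $\mu(\FF)$. By \eqref{ideals}, the map $\eta\mapsto\eta\fa\fb^{-1}$ is a bijection from these cosets onto the ideals of $\fo$ of norm $n$ in the class of $\fa\fb^{-1}$.

Now let $\eta=\beta_\fb\alpha\beta_\fa^{-1}\notin K$ with $\alpha\in\OO(n)$ and $n\le1/\delta$. Fix a nonzero $\xi\in\fo$ of trace zero and put $\xi^2=k$, a non-square integer. The element $\xi'=\eta^{-1}\xi\eta$ is different from $\xi$, and its fixed point or axis is $\eta^{-1}\fs$. If $\xi'=-\xi$ then $\eta$ preserves $\fs$ without being in $K$. This forces $d=1$ and $\eta$ to be a half turn about a point of $\fs$. Such an $\eta$ exchanges the two sides of $\fs$ and contributes nothing.

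Suppose then that $\xi'\ne\pm\xi$ and put $\theta=\tr(\xi\xi')/(2k)$. We have $\theta\ne\pm1$. Otherwise $\xi\mp\xi'$ would be a nonzero nilpotent element of $B$ anticommuting with $\xi$. Then $B$ would be split, $\xi$ would preserve a rational line, and $k$ would be a square. Moreover
\[
 n\tr(\xi\xi')=\tr\big(\beta_\fa^{-1}\xi\beta_\fa\cdot n\alpha^{-1}\cdot\beta_\fb^{-1}\xi\beta_\fb\cdot\alpha\big)\in\Z,
\]
so $\big||\theta|-1\big|\gg1/n$. The number $|\theta|$ is the hyperbolic cosine of the distance between $\fs$ and $\eta^{-1}\fs$, or the cosine of their angle if they are crossing geodesics. Hence this distance or angle is $\gg n^{-1/2}\ge\delta^{1/2}$. For small $\delta$ only crossing geodesics contribute to \eqref{overlap2}, and each contributes an area $O(\delta^2n^{1/2})$. A contributing coset has a representative with $\eta\FF\cap\FF\ne\emptyset$, and then $\alpha/\sqrt n$ lies in a fixed compact set. As $\OO$ is a lattice in $M_2(\R)$, there are $O(n^2)$ such $\alpha$. Thus the terms with $\eta\notin K$ add $O\big(\mu(\FF)n^2\delta\big)$ to \eqref{overlap2}.

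It follows that $F_\psi=\sum_\fa\overline{\psi(\fa)}F_\fa$ has type $\lambda_\psi$ and mass $|G|\mu(\FF)$, and $F_\fo=|G|^{-1}\sum_\psi F_\psi$. Finally, $F_{\fs,\delta}$ is a constant multiple of $F_\fo$ if $d=0$. If $d=1$ it is, almost everywhere, the sum of the functions $F_\fo$ for the two choices of $\Omega$.
\end{proof}

\begin{lemma}\label{primes}
With the sums running over $p\le Y$, $p\nmid q$, we have
\[
 \sum\frac{\lambda_\psi(p)^2}p=\nu_\psi\log\log Y+O(1),
\]
where $\nu_\psi=2$ if $\psi^2=1$ and $\nu_\psi=1$ otherwise. If $\psi'$ is a narrow class character of an order in a quadratic field not isomorphic to $K$, with discriminant dividing $q$, then
\[
 \sum\frac{(\lambda_\psi(p)-\lambda_{\psi'}(p))^2}p\ge2\log\log Y-O(1).
\]
\end{lemma}

\begin{proof}
By class field theory $\psi$ induces a two-dimensional Artin representation $\sigma_\psi$ whose trace at the Frobenius of $p$ is $\lambda_\psi(p)$. Its determinant is the quadratic character $\chi_K$ of $K$. It is irreducible if $\psi^2\ne1$, and otherwise it is a sum of two distinct characters. By Chebotarev's theorem the coefficients of $\log\log Y$ in the two sums are the squared norms of $\tr\sigma_\psi$ and of $\tr\sigma_\psi-\tr\sigma_{\psi'}$. The latter is a virtual character of degree zero. It is nonzero because the determinants differ, so its squared norm is at least $2$.
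\end{proof}

\section{Proof of the main result}

The key point is that two functions of different types are almost orthogonal, and they remain so after applying any operator that commutes with the Hecke operators. To show it we apply Cauchy's inequality with a short Euler product on one side and its inverse on the other. This use of the weights comes from \cite{CCLR}. The replacement of the Euler product by truncated exponentials over blocks of primes is due to Radziwi\l\l\ and Soundararajan \cite{RS}.

Write $e_l(x)=\sum_{k\le l}x^k/k!$. The following inequalities are familiar in that method.

\begin{lemma}\label{trunc}
For $l\ge2$ even and $x\in\R$,
\[
 e_l(x)>0,\qquad e_l(x)e_l(-x)\ge1\qquad\text{and}\qquad|e_l(x)-e^x|\le2^{-l}e^{3|x|}.
\]
\end{lemma}

\begin{proof}
The derivative of $e_l(x)e_l(-x)$ is $x^l\big(e_{l-1}(x)-e_{l-1}(-x)\big)/l!$, which has the sign of $x$. This gives the second inequality. In particular $e_l$ does not vanish, which gives the first. The third follows from Taylor's formula and $|x|^{l+1}/(l+1)!\le2^{-l-1}e^{2|x|}$.
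\end{proof}

\begin{proposition}\label{key}
Let $2\le Y\le\delta^{-1/20}$. Suppose that $F$ and $F'$ have types $b$, $b'$ and masses $M$, $M'$, on $\PP$ and up to $Y^6$. If $U$ is bounded and commutes with the Hecke operators, then
\[
 |\langle UF,F'\rangle|\ll\|U\|\,(MM')^{1/2}\exp\Big(-\frac18\sum_{p\in\PP,\ p\le Y}\frac{(b(p)-b'(p))^2}p\Big).
\]
The implied constant depends only on the constants in \eqref{type}.
\end{proposition}

\begin{proof}
We may assume that $\PP\subset(100,Y]$. Put $a_p=b(p)-b'(p)$, so that $|a_p|\le4$. For $j\ge1$ let $Y_j=Y^{e^{1-j}}$ and $\PP_j=\PP\cap(Y_{j+1},Y_j]$. We consider only the nonempty blocks, and for them $Y_j>100$ and $\sum_{p\in\PP_j}1/p\ll1$. Define polynomials in variables $x_p$, $p\in\PP$, by
\[
 Z_j=\sum_{p\in\PP_j}\frac{a_px_p}{2\sqrt p}\qquad\text{and}\qquad P_\pm=\prod_je_{2j}(\pm Z_j).
\]
By Lemma~\ref{trunc}, $P_\pm>0$ and $P_+P_-\ge1$ for all real values of the variables. Substituting the commuting self-adjoint operators $T_p$ for $x_p$, we obtain positive invertible operators $W_\pm$ with $W_+^{-1}\le W_-$. They commute with $U$, so
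\begin{equation}\label{cauchy}
 |\langle UF,F'\rangle|^2=\big|\langle UW_+^{-1/2}F,W_+^{1/2}F'\rangle\big|^2
 \le\|U\|^2\,\langle W_-F,F\rangle\,\langle W_+F',F'\rangle.
\end{equation}

Using \eqref{hecke}, write $W_\pm=\sum c_\pm(n)T_n$. The integers that occur are composed of primes of $\PP$, and they do not exceed
\[
 \prod_jY_j^{2j}\le Y^{2/(1-1/e)^2}\le Y^6.
\]
Multiplying a combination of the $T_n$ by $T_p$ at most doubles the $\ell^1$ norm of its coefficients. Hence multiplying by $Z_j$ increases this norm by a factor at most $8Y_j^{1/2}$. Since $1+8Y_j^{1/2}\le Y_j$, we also have $\sum|c_\pm(n)|\le Y^6$.

Next we interpret the main term of \eqref{type} as an expectation. By \eqref{hecke}, $T_{p^k}=C_k(T_p)$ where $C_k(2\cos\vartheta)=\sin(k+1)\vartheta/\sin\vartheta$. The polynomials $C_k$ are orthonormal for the Sato--Tate measure on $[-2,2]$, and there $|C_k|\le k+1$. For $p>100$ the function
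\[
 \sum_{k\ge0}\frac{b(p^k)}{p^{k/2}}\,C_k(x)
\]
is positive on $[-2,2]$, so it is a probability density with respect to this measure. Let the $x_p$ be independent random variables with these densities, and write $\Ee_b$ for the expectation. Then $\Ee_b\prod_{p^k\|n}C_k(x_p)=b(n)/\sqrt n$. As $\delta Y^{18}\le Y^{-2}$, we deduce from \eqref{type} that
\begin{equation}\label{model}
\begin{aligned}
 \langle W_-F,F\rangle&=M\big(\Ee_bP_-+O(Y^{-2})\big),\\
 \langle W_+F',F'\rangle&=M'\big(\Ee_{b'}P_++O(Y^{-2})\big).
\end{aligned}
\end{equation}

We have $\Ee_bx_p=b(p)p^{-1/2}$, $\Ee_bx_p^2=1+O(1/p)$ and $|x_p|\le2$. Therefore, for $|s|\le6$,
\[
 \Ee_b\exp\Big(\frac{sx_p}{\sqrt p}\Big)=\exp\Big(\frac{sb(p)+s^2/2}p+O\big(p^{-3/2}\big)\Big).
\]
In particular $\Ee_be^{sZ_j}\asymp1$ for $|s|\le3$, and the last inequality of Lemma~\ref{trunc} gives
\[
 \Ee_b\,e_{2j}(\pm Z_j)=\big(1+O(4^{-j})\big)\,\Ee_be^{\pm Z_j}.
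\]
The same holds for $b'$. The blocks are independent, so
\begin{align*}
 \Ee_bP_-&\ll\exp\sum_{p\in\PP}\frac1p\Big(\frac{a_p^2}8-\frac{a_pb(p)}2\Big),\\
 \Ee_{b'}P_+&\ll\exp\sum_{p\in\PP}\frac1p\Big(\frac{a_p^2}8+\frac{a_pb'(p)}2\Big).
\end{align*}
Each right hand side is at least a fixed negative power of $\log 3Y$, so it absorbs the error in \eqref{model}. Their product is $\exp\big(-\frac14\sum a_p^2/p\big)$, and \eqref{cauchy} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ be large and $\delta\le\frac14X^{-1/4}$. We check \eqref{goal}, decomposing $F_{\fs,\delta}$ as in Lemma~\ref{special}. Note that any $Y\le X^{1/80}$ satisfies $Y\le\delta^{-1/20}$ and $Y^6\le1/\delta$.

Suppose that $z$ is not a CM point and take $Y=L^{1/80}$. We may assume $Y\ge2$, since otherwise \eqref{trivial} suffices. Then $Y^6<L\le L(z,2\delta)$, so $F_{z,\delta}$ has type $b_0$ by Lemma~\ref{generic}. As $b_0(p)=0$, Proposition~\ref{key} and the first part of Lemma~\ref{primes} give \eqref{goal} with $\omega=(\log 3L)^{-1/8}$. They give it with $\omega=(\log 3L)^{-1/4}$ if $\psi^2=1$ for every $\psi$.

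If $z$ is a CM point, we also decompose $F_{z,\delta}$ by Lemma~\ref{special} and take $Y=X^{1/80}$. The second part of Lemma~\ref{primes} gives \eqref{goal} with $\omega=(\log X)^{-1/4}$.

Proposition~\ref{reduc} now yields the stated bounds. They are $o(X^{2/3})$ because $L\to\infty$ when $z$ is not a CM point.
\end{proof}

For the remaining results we need the shape of the elements that almost fix $z$. The stabilizer of $z$ in $\mathrm{SL}_2(\R)$ consists of the matrices $\cos\vartheta+J_z\sin\vartheta$. By the Cartan decomposition, if $\alpha\in\OO(n)$ and $\rho(\alpha z,z)\le\varepsilon\le1$ then
\begin{equation}\label{near}
 2\alpha-\tr\alpha=cJ_z+O(\varepsilon\sqrt n)\qquad\text{for some real }c\ll\sqrt n.
\end{equation}
The left hand side is an element of $\OO$ of trace zero, and it vanishes only if $\alpha$ is a scalar.

\begin{proof}[Proof of Theorem~\ref{geod}]
By Theorem~\ref{main} we may assume that $z$ is not a CM point. By Proposition~\ref{reduc} it is enough to prove \eqref{goal} with $\omega=(\log X)^{-1/24}$. Fix $\delta\le\frac14X^{-1/4}$ and put $L_1=\min\big(X,L(z,2\delta)\big)$. If $\log L_1\ge(\log X)^{1/3}$, the previous proof applies with $Y=L_1^{1/80}$.

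Assume $\log L_1<(\log X)^{1/3}$ and take $Y=X^{1/80}$. There is a non-scalar $\alpha\in\OO(L_1)$ with $\rho(\alpha z,z)\le2\delta$. In \eqref{near} we have $|c|\gg1$, because $\OO$ is discrete. Hence $2\alpha-\tr\alpha$ has determinant $c^2+O(\delta L_1)$, which is positive and $O(L_1)$. Thus $K'=\Q(\alpha)$ is an imaginary quadratic field, and the order $\fo'=K'\cap\OO$ has discriminant $-Q$ with $3\le Q\ll L_1$.

Let $\alpha'\in\OO(n)$ with $n\le Y^6$ and $\rho(\alpha'z,z)\le2\delta$. By \eqref{near} the element $\alpha\alpha'-\alpha'\alpha$ of $\OO$ is $O(\delta Y^6)=o(1)$. It is therefore zero, and $\alpha'\in\fo'$. Let $\PP$ be the set of primes $p>Q$, $p\nmid q$, that are inert in $K'$. If $n$ is composed of primes of $\PP$, then $n$ must be a square and $\alpha'/\sqrt n$ must be a unit of $\fo'$. Consequently, for $n\le Y^6$ composed of primes of $\PP$, the sum over $\alpha$ in \eqref{overlap} vanishes if $n$ is not a square, and otherwise it is the same as for $n=1$. This means that $F_{z,\delta}$ has type $b_0$ and mass $\|F_{z,\delta}\|^2\ll\delta^2$, on $\PP$ and up to $Y^6$. By Lemma~\ref{special} and Proposition~\ref{key}, it remains to show
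\begin{equation}\label{inert}
 \sum_{p\in\PP,\ p\le Y}\frac{\lambda_\psi(p)^2}p\ge\frac13\log\log X-O(1).
\end{equation}

Let $\chi$ be a nonprincipal Hecke character of finite order of $\Q$ or $K$, with conductor of norm $O(Q^2)$. Hadamard's factorization gives the classical inequality $-\Re\,(L'/L)(\sigma,\chi)\le O(\log Q)$ for $1<\sigma\le2$. Integrating it between $1+1/\log Y$ and $1+1/\log Q$, we get
\begin{equation}\label{oneside}
 \Re\sum_{Q<\mathrm N\fp\le Y}\frac{\chi(\fp)}{\mathrm N\fp}\le O(1).
\end{equation}
Let $\chi'$ be the quadratic character of $K'$. For $p\nmid q$ we have $\lambda_\psi(p)^2=1+\chi_K(p)+\lambda_{\psi^2}(p)$. The characters $\chi'$, $\chi'\chi_K$ and $\psi^2\cdot(\chi'\circ\mathrm N)$ are nontrivial at the real places, because $K$ is real and $K'$ is imaginary. Applying \eqref{oneside} to the three of them, we see that the sum of $\chi'(p)\lambda_\psi(p)^2/p$ over $Q<p\le Y$, $p\nmid q$, is bounded above. By Lemma~\ref{primes}, twice the sum in \eqref{inert} is then
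\[
 \sum_{Q<p\le Y,\ p\nmid q}\frac{(1-\chi'(p))\lambda_\psi(p)^2}p
 \ge\log\frac{\log Y}{\log Q}-O(1)\ge\frac23\log\log X-O(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the corollaries]
If $z$ is neither CM nor Liouville, \eqref{near} shows that, for some fixed $A$, a non-scalar $\alpha\in\OO(n)$ with $\rho(\alpha z,z)\le\varepsilon$ satisfies $\varepsilon\sqrt n\gg n^{-A/2}$. Hence $L(z,\varepsilon)\gg\varepsilon^{-2/(A+1)}$, and this gives Corollary~\ref{dioph}.

For Corollary~\ref{example}, note that $2\cosh\rho(\gamma(iy),i)=y(a^2+c^2)+y^{-1}(b^2+d^2)$. The order of $i$ has class number one, and $iy$ has CM by $\Q(i)$ only when $y$ is rational. The area of the modular surface is $\pi/3$, and each $\gamma$ corresponds to two matrices.

For Corollary~\ref{quad}, let $\OO$ be the Eichler order of level $2$ formed by the integral matrices whose two rows have the same sum modulo $2$. The solutions of $u^2+v^2=n^2+k$ correspond bijectively to the elements
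\[
 \xi=\begin{pmatrix}u&v+n\\v-n&-u\end{pmatrix}\in\OO\qquad\text{with}\quad\tr\xi=0,\quad\xi^2=k.
\]
By the reduction theory of binary quadratic forms, they fall into finitely many $\Gamma$-conjugacy classes. If $k<0$, the fixed point $\fs$ of $\xi$ is a CM point whose field is not isomorphic to $\Q(i)$, and $|n|=|k|^{1/2}\cosh\rho(i,\fs)$. If $k>0$, the axis $\fs$ of $\xi$ is a closed geodesic and $|n|=k^{1/2}\sinh\rho(i,\fs)$. So the number of solutions with $|n|\le x$ is a fixed finite linear combination of the counting functions in Theorem~\ref{main}, with $z=i$ and $X=2|k|^{-1/2}x+O(1)$.
\end{proof}

\section{Comparison with other results and further comments}

The main estimate of \cite{CCLR} is
\[
 \sum_{t_j\le T}|u_j(z)u_j(w)|\ll T^2(\log T)^{-1/4}
\]
for the Hecke--Maass cusp forms of the modular group and Heegner points of different squarefree discriminants. It is proved there through Waldspurger's formula and twisted first moments of Rankin--Selberg $L$-functions. Our argument gives the following extension.

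\begin{theorem}\label{abs}
Let $\fs$ and $z$ be as in Theorem~\ref{main}, with $z$ not Liouville. Let $\{u_j\}$ be an orthonormal basis of the discrete spectrum formed by eigenfunctions of the Laplacian and of the Hecke operators. Then
\[
 \sum_{0\le t_j\le T}|u_j(\fs)u_j(z)|\ll T^{2-d/2}(\log T)^{-\kappa}.
\]
Here $\kappa=1/4$ if $z$ is a CM point or $G$ has exponent at most $2$, and $\kappa=1/8$ otherwise.
\end{theorem}

\begin{proof}
Take $X=T^4$ and $\delta=1/(4T)$. We have proved \eqref{goal} with $\omega\ll(\log T)^{-\kappa}$. Let $U$ multiply each $u_j$ with $0\le t_j\le T$ by a number of modulus one and annihilate the rest of the spectrum. By \eqref{unfold} and Lemma~\ref{transf}\,(i), these numbers can be chosen so that $\langle UF_{\fs,\delta},F_{z,\delta}\rangle\gg\delta^{4-d}\sum|u_j(\fs)u_j(z)|$.
\end{proof}

What frees the second point is that the twisted moments needed in Cauchy's inequality are areas of intersection, as in \eqref{overlap} and \eqref{overlap2}. They are therefore available with no $L$-function and no Fourier expansion. This way of computing them belongs to the amplification method of Iwaniec and Sarnak \cite{IwSa}, and Mili\'cevi\'c \cite{milicevic} used it at CM points to produce large values of eigenfunctions. A non-CM point sees the Hecke eigenvalues distributed according to the Plancherel measure, whereas $\fs$ sees a bias of size $\lambda_\psi(p)p^{-1/2}$ at each prime. The two product measures are mutually singular by Kakutani's criterion \cite{kakutani}, and Proposition~\ref{key} is a quantitative form of this fact. Fractional moments play a related role in the work of Blomer and Brumley on toric periods \cite{BB}.
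\medskip

The same description shows the limits of the method. The saving is governed by $\sum_{p\le Y}1/p$, so it cannot exceed a power of $\log X$. Two non-CM points have the same type, and two CM points with the same field both have a component attached to the trivial character. In these cases Proposition~\ref{key} gives nothing. For $z=w$, which is the situation in the additive problem, the local Weyl law shows that the sum in Theorem~\ref{abs} has order $T^2$. A better error term there must come from the oscillation of $X^{it_j}$, which we have not used.

\end{document}
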